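\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} #2\\}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\title{Stable grazing motions in softened Sinai billiards and hard-ball gases.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
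\maketitle

\begin{abstract}
A hard impact is an idealisation of a steep repulsive force. Smoothing the impacts of a
chaotic billiard is known to create stable motion near certain special orbits. We prove
that stable motion can be created for every Sinai billiard, in every dimension, and for
every gas of hard balls covered by the Boltzmann--Sinai ergodic theorem. Each of these is a
limit of smooth Hamiltonian systems that have a positive measure of KAM tori, and so are not
ergodic. The potentials are purely repulsive and depend only on distance. If the billiard is
ergodic, the tori become dense in phase space in the limit. It follows that, at fixed
density, a gas with a $C^\infty$-generic repulsive hard-core pair potential is non-ergodic
at arbitrarily high energies. The proof describes near-grazing encounters by velocities
instead of displacements. This turns each encounter into a smooth shear, and allows all
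stability multipliers of a long periodic orbit to be moved onto the unit circle.
\end{abstract}

\section{Introduction}

Molecules repel one another strongly at short range. Replacing this repulsion by an elastic
impact gives a billiard, and for billiards Boltzmann's ergodic hypothesis can be proved.
Sinai \cite{Si70} did this for a particle moving among convex scatterers on the two-torus.
After work by many authors, Sim\'anyi \cite{Si02,Si13} completed the proof for any number of
hard balls on a torus of any dimension; see \cite{Sz17} for a survey.

One would like to know whether these theorems persist for the smooth systems that the
billiards are meant to model. Transversal impacts are reproduced faithfully by a steep
potential. Grazing impacts are not, because there the billiard has a square-root singularity.

Turaev and Rom-Kedar \cite{TuRo98} showed that, in the plane, a grazing periodic or
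homoclinic orbit produces elliptic islands in nearby smooth systems. They conjectured that
tables with such orbits are dense, and hence that every planar dispersing billiard is a limit
of non-ergodic smooth flows. Donnay found islands for circularly symmetric potentials
\cite{Do96}, and for two particles on the two-torus \cite{Do99}.

With more degrees of freedom there is a new difficulty. One grazing event acts in one
direction, whereas stability requires every unstable direction to be removed. Rapoport
{\em et al.}~\cite{RaRo08} achieved this in any dimension for a highly symmetric table with a
corner. Later Rom-Kedar and Turaev \cite{RoTu24} proved non-ergodicity at all high energies
for $N$ repelling particles in suitable containers, including rectangular boxes. In their
stable motions the particles never collide. Thus each known construction starts from a
special orbit. To our knowledge it has remained open whether an arbitrary given Sinai
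billiard, or hard-ball gas, is a limit of non-ergodic smooth systems. The programme to which
this question belongs is reviewed in \cite{RoTu12}.

Here we answer the question affirmatively. We do not deform the table, we use no symmetry,
and the stable motions follow typical billiard orbits with many impacts. The only object we
vary is one function of one variable: the potential as a function of distance.

Our approach has a parallel in the analysis of impact oscillators by Simpson and Ghosh
\cite{SiGh26}. They remove the square-root singularity by taking the impact velocity as the
independent variable. They then solve for the parameter, instead of for the orbit, and so
locate the stable motions created by resonant grazing. Velocities play a similar role at two points in our proof. In
Lemma \ref{le:rescale}, the normal velocity serves as the independent variable through a
near-grazing encounter, which reduces the encounter to a smooth shear. In
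Lemma \ref{le:place}, we take the velocity jumps at many encounters as the unknowns, solve
linear equations for them, and only afterwards read off the parameters. We borrow the
use of rescaled return maps from \cite{TuRo98}, the closing lemma from \cite{Ka80}, and an
accessibility argument from control theory \cite{Kr74}.

The theorems are stated in \S\ref{sec:results} and specialised to soft spheres in
\S\ref{sec:gas}. In \S\ref{sec:billiard} we construct suitable periodic billiard orbits, and
in \S\ref{sec:soft} we stabilise them. The scope of the results is discussed in
\S\ref{sec:conc}.

\section{Main results}
\label{sec:results}

\subsection{A class of billiards}

Let $X$ be a Euclidean space of dimension $n+1$, let $\Lambda \subset X$ be a lattice, and let
$d \ge 2$. For each $l$ in a non-empty finite set, let $\pi_l : X \to \R^d$ be a linear
surjection for which $\pi_l \Lambda$ is a lattice. Let $B_l \subset \R^d$ be a compact convex
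body whose boundary is $C^\infty$ with positive definite second fundamental form. The
{\em gap functions} are
\begin{equation}
\rho(q) = \text{signed distance from $\pi_l q$ to $B_l + a$}, \qquad a \in \pi_l \Lambda .
\end{equation}
They are uniformly Lipschitz, and are smooth where $\rho > -r_*$, for some $r_* > 0$. The
table $Q \subset X/\Lambda$ is the closure of the set on which all gap functions are
positive. A point moves in $Q$ at unit speed and reflects elastically at $\partial Q$. We
treat two cases.
\begin{enumerate}
\item[(S)] {\em Sinai billiards.} Here $X = \R^d$, each $\pi_l$ is the identity, and the
bodies $B_l + a$ are pairwise disjoint.
\item[(H)] {\em Hard balls.} There are $N \ge 2$ balls of diameter $\sigma$ and masses
$m_i > 0$ on $\R^d/\Z^d$, with zero total momentum and with common translations factored out.
So $X = \{ q \in (\R^d)^N \mid \sum m_i q_i = 0 \}$ with $|q|^2 = \sum m_i |q_i|^2$. For each
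pair, $\pi_{ij} q = q_i - q_j$ and $B_{ij}$ is the ball of radius $\sigma$ about $0$. The
lattice consists of those $q$ for which every $\pi_{ij} q$ lies in $\Z^d$.
\end{enumerate}

An orbit is {\em regular} if its impacts do not accumulate, and each is transversal with
exactly one gap function vanishing. Almost every orbit is regular. Let $f : \cM \to \cM$ be
the map from one impact to the next. The space $\cM$ has dimension $2n$, and $f$ preserves a
smooth probability measure $\mu$.

\begin{assumption}
The billiard is of type (S) or (H), $Q \ne \emptyset$, and all Lyapunov exponents of $f$ are
non-zero $\mu$-almost everywhere.
\label{as:hyp}
\end{assumption}

Every billiard of type (S) satisfies Assumption \ref{as:hyp} \cite{SiCh87,Sz17}. It is known
to be ergodic if $d=2$ \cite{Si70} or if the scatterers are algebraic \cite{BaCh02}. A
billiard of type (H) satisfies Assumption \ref{as:hyp} and is ergodic for all $N$, $d$, and
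masses, under the standing hypothesis of that theory that $\sigma$ is small enough for the
interior of $Q$ to be connected \cite{Si02,Si13}.

\subsection{Soft potentials}

For an integer $s \ge 0$ and $\eta > 0$, let
\begin{equation}
\| U \|_{s,\eta} = \max_{0 \le i \le s} \, \sup_{r \ge \eta} \, (1+r)^{d+1} \big| U^{(i)}(r) \big| .
\label{eq:norms}
\end{equation}
A {\em repulsive potential} is a $C^\infty$ function $U$ on an interval $(r_0,\infty)$, where
$-r_* \le r_0 \le 0$, such that $U' < 0$ and all the seminorms \eqref{eq:norms} are finite.
Its {\em soft system} has Hamiltonian
\begin{equation}
H(q,p) = \tfrac{1}{2} |p|^2 + \sum_\rho U(\rho(q)),
\label{eq:H}
\end{equation}
where the sum is over all gap functions. We consider energies $E < \sup U$. The next
definition is a version of the conditions in \cite{TuRo98,RaRo07}.

\begin{definition}
A family of repulsive potentials $U_\ee$ with $\sup U_\ee > 1$ is a {\em softening} if, as
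$\ee \to 0$, every $\| U_\ee \|_{s,\eta}$ tends to zero, and the inverse functions
$U_\ee^{-1}$ tend to zero with all derivatives on compact subsets of $(0,1]$.
\end{definition}

Examples are $e^{-r/\ee}$, and $\ee r^{-\alpha}$ with $\alpha \ge d+1$. The following result
of \cite{TuRo98,RaRo07} shows that a softening approximates the billiard in a strong sense. A
proof for our setting is given in Appendix \ref{app}.

\begin{lemma}
Consider a softening at energy $\frac{1}{2}$, and a finite piece of a regular billiard orbit
with both ends in the interior of $Q$. Near this piece, as $\ee \to 0$, the transition maps
between transversal sections in the interior of $Q$ converge with all derivatives to those of
the billiard. Positions converge uniformly, and away from the impact times orbits converge
with all derivatives.
\label{le:wall}
\end{lemma}

\subsection{KAM-stable periodic orbits}

A matrix in $\Sp = \Sp(2n,\R)$ is {\em elliptic} if its eigenvalues
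$e^{\pm i \theta_1},\ldots,e^{\pm i \theta_n}$ are distinct and lie on the unit circle. It is
{\em non-resonant} if also $\sum j_a \theta_a \notin 2 \pi \Z$ for all $j \in \Z^n$ with
$0 < \sum |j_a| \le 4$. Near a fixed point with such a derivative, a symplectic map has a
Birkhoff normal form. Up to third order, this is the linear part composed with the time-one
map of a quadratic form in the actions $I_1,\ldots,I_n$.

We call the fixed point {\em KAM-stable} if this quadratic form is non-degenerate. A periodic
orbit of \eqref{eq:H} is KAM-stable if it gives a KAM-stable fixed point of its return map
within the energy surface. This property persists under $C^3$-small symplectic perturbations
of the return map.

By the KAM theorem \cite[Appendices 7 and 8]{Ar89}, \cite{Po82}, every neighbourhood of a
KAM-stable fixed point of a $C^\infty$ symplectic map contains a set of invariant tori of
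positive measure. So {\em an energy surface with a KAM-stable periodic orbit is not ergodic},
and the same is true for all nearby energies and all $C^\infty$-nearby Hamiltonians.

\subsection{Loss of ergodicity}

An orbit of energy $E$ is {\em $\eta$-dense} if every state of the billiard is at distance
less than $\eta$ from some point $\big( q(t), p(t)/\sqrt{2E} \big)$.

\begin{theorem}[steep potentials]
Suppose Assumption \ref{as:hyp} holds. Let $U_\ee$ be a softening and $\eta > 0$. There exist
$\ee_0 > 0$ and a compact set $K \subset (0,\infty)$ with the following property. For all
$\ee < \ee_0$, $s \ge 0$, and $\delta > 0$, there is a $C^\infty$ function $w$, supported in
$K$ and satisfying
\begin{equation}
\| w \|_{C^1} + \| w \|_{s,\eta} < \delta,
\label{eq:small}
\end{equation}
such that $U_\ee + w$ is a repulsive potential with a KAM-stable periodic orbit of energy
$\frac{1}{2}$. If the billiard is ergodic, this orbit can be taken $\eta$-dense.
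\label{th:main}
\end{theorem}

\begin{corollary}
Every billiard satisfying Assumption \ref{as:hyp} has a softening all of whose members are
non-ergodic at energy $\frac{1}{2}$.
\label{co:soft}
\end{corollary}

A billiard is also the high-energy limit of a single potential with a hard core. Let $\cU$ be
the set of repulsive potentials on $(0,\infty)$ with $U(r) \to \infty$ as $r \to 0$. We give
$\cU$ the $C^\infty$ topology defined by the seminorms \eqref{eq:norms}.

\begin{theorem}[generic potentials]
Suppose Assumption \ref{as:hyp} holds. For every $U$ in a dense $G_\delta$ subset of $\cU$,
the energies at which \eqref{eq:H} has a KAM-stable periodic orbit form an unbounded open set.
If the billiard is ergodic, then for each $\eta > 0$ the same holds with the orbits required
to be $\eta$-dense.
\label{th:generic}
\end{theorem}

\section{A gas of soft spheres}
\label{sec:gas}

In case (H), write $\phi(\sigma + r) = U(r)$. Then \eqref{eq:H} is the reduction of
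\begin{equation}
\sum_{i=1}^N \frac{m_i |\dot{q}_i|^2}{2} + \sum_{i<j} \sum_{a \in \Z^d} \phi \big( |q_i - q_j - a| \big),
\label{eq:gas}
\end{equation}
the energy of $N$ particles with a central pair force and periodic boundary conditions. A
standard choice is the inverse power $\phi_\alpha(R) = (\sigma/R)^\alpha$. With
$\ee = \frac{1}{\alpha}$ we have
\[
U_\ee(r) = \left( 1 + \tfrac{r}{\sigma} \right)^{-1/\ee}, \qquad
U_\ee^{-1}(u) = \sigma \left( u^{-\ee} - 1 \right),
\]
so these potentials form a softening. Orbits on the tori stay close to the periodic orbit for
all time, hence Theorem \ref{th:main} gives the following.

\begin{proposition}
Fix $N \ge 2$, $d \ge 2$, the masses, and a diameter for which the hard-ball gas is hyperbolic
and ergodic. Let $\eta > 0$. For every sufficiently large $\alpha$, there are smooth strictly
decreasing functions $\phi$, with $\phi - \phi_\alpha$ arbitrarily small in $C^1$, for which
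\eqref{eq:gas} has a positive measure of invariant tori on the reduced surface of energy
$\frac{1}{2}$. Every orbit on these tori is $\eta$-dense.
\end{proposition}

These motions are quasi-periodic, yet they pass close to every state of the gas. Also, a
countable intersection of dense $G_\delta$ subsets of $\cU$ is dense. So by
Theorem \ref{th:generic}, one generic potential is non-ergodic at arbitrarily high energies
for each gas in any given countable family.

\section{Calculations for the billiard}
\label{sec:billiard}

In \S\ref{sub:enc} we attach a shear to each close approach, and in \S\ref{sub:blocks} we
show that these shears generate the symplectic group. In \S\ref{sub:closing} we find periodic
orbits on which they can be adjusted independently.

\subsection{Encounters and shears}
\label{sub:enc}

An {\em encounter} on a billiard orbit or soft orbit is a pair $(\rho,t_0)$, where $t_0$ is
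not an impact time, such that
\[
r = \rho(q(t_0)) > 0, \qquad \frac{d}{dt} \rho(q(t_0)) = 0, \qquad
\kappa = \frac{d^2}{dt^2} \rho(q(t_0)) > 0 .
\]
That is, the orbit grazes the surface $\rho = r$. We call $r$ the {\em gap} and
$\nu = \nabla \rho(q(t_0))$ the {\em normal}. On a straight flight with velocity $v$, the
condition $\kappa > 0$ is automatic if $\pi_l v \ne 0$.

An encounter persists on nearby orbits, so its gap is a smooth function $g$ on any transversal
section in the energy surface. In terms of the variation $(\delta q, \delta p)$ of the orbit,
\begin{equation}
dg = \ip{\nu}{\delta q(t_0)} .
\label{eq:dg}
\end{equation}
Let $\omega$ be the symplectic form $dq \wedge dp$. The {\em vector} $\xi$ of the encounter
is defined by $dg = \omega(\xi,\cdot)$. It is the impulse $(0,-\nu)$ carried to the section
by the linearised flow. The associated {\em shears} are
\begin{equation}
T_\xi(k) Z = Z + k \, \omega(\xi,Z) \, \xi, \qquad k \in \R .
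\end{equation}
Notice $T_\xi(k)$ is the time-$k$ map of $\frac{1}{2} \omega(\xi,\cdot)^2$, and
$T_\xi(k) G = G \, T_{G^{-1} \xi}(k)$ for all $G \in \Sp$.

An encounter on a periodic orbit is {\em isolated} if, for every other pair $(\rho,t)$ in one
period with $\rho(q(t)) = r$, the time $t$ is not an impact time and
$\frac{d}{dt} \rho(q(t)) \ne 0$.

For the billiard we take $\delta q$ and $\delta p$ orthogonal to the velocity. Then
$|\delta q|$ is continuous and, because the scatterers are convex, $\ip{\delta q}{\delta p}$
is non-decreasing \cite{SiCh87}. Hence for a non-zero variation,
\begin{equation}
\delta q(t_0) = 0 \quad \Longrightarrow \quad
\text{$|\delta q(t)|$ increases strictly as $t$ moves away from $t_0$.}
\label{eq:noconj}
\end{equation}

\subsection{Encounters with distant scatterers}
\label{sub:blocks}

A {\em block} is a list of encounters at increasing times, with vectors
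$\xi_1,\ldots,\xi_\ell$, such that the map
\begin{equation}
\R^\ell \to \Sp, \qquad k \mapsto T_{\xi_\ell}(k_\ell) \cdots T_{\xi_1}(k_1),
\label{eq:block}
\end{equation}
is a submersion at some point. This is an open condition on the vectors, and does not depend
on the section.

\begin{lemma}
For almost every $x \in \cM$, the flight from $x$ to $f(x)$ contains a block.
\label{le:block}
\end{lemma}

\begin{proof}
Write the flight as $q + t v$ for $0 < t < \tau$. We may assume no $\pi_l v$ is a multiple of
a vector in the lattice dual to $\pi_l \Lambda$. In case (H) we may also assume that, for
distinct $i,j,k$, the vectors $v_i - v_j$ and $v_i - v_k$ are neither parallel nor orthogonal.
The possible normals form the set
\[
\cN = \left\{ \pi_l^* e \,\middle|\, |e| = 1, \ e \perp \pi_l v, \ l \text{ arbitrary} \right\}
\subset v^\perp .
\]
Call a set of vectors {\em linked}, for a bilinear form, if any two are joined by a chain in
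which consecutive vectors have non-zero product.

\step{1}{The normals span $v^\perp$ and are linked.}
This is clear in case (S). In case (H), suppose $z \in X$ is orthogonal to $\cN$. Then
$z_i - z_j = \alpha_{ij} (v_i - v_j)$ for some numbers $\alpha_{ij}$. Summing around triangles
shows that these numbers are all equal, so $z$ is a multiple of $v$. The normals of one pair
are linked because $\pi_{ij}^*$ is a multiple of an isometry. For pairs with a common ball,
$\ip{\pi_{ij}^* e}{\pi_{ik}^* e'} = \ip{e}{e'}/m_i$, which is non-zero for some admissible $e$
and $e'$.

\step{2}{Generate the group.}
At time zero, an encounter with time $t$ and normal $\nu$ has vector $(t \nu, -\nu)$. The
symplectic product of two such vectors is $(t'-t) \ip{\nu}{\nu'}$. So by Step 1, these
vectors, for $t \in \R$ and $\nu \in \cN$, span $\R^{2n}$ and are linked for $\omega$.

Let $\mathfrak{g}$ be the Lie algebra generated, under the Poisson bracket, by the squares of
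the corresponding linear forms $\lambda$. We have
\[
\{ \lambda_1^2, \lambda_2^2 \} = 4 \{ \lambda_1, \lambda_2 \} \lambda_1 \lambda_2, \qquad
\{ \lambda_0 \lambda_1, \lambda_2^2 \} = 2 \{ \lambda_1, \lambda_2 \} \lambda_0 \lambda_2
+ 2 \{ \lambda_0, \lambda_2 \} \lambda_1 \lambda_2 .
\]
Thus if $\lambda_0 \lambda_1 \in \mathfrak{g}$ and $\{ \lambda_1, \lambda_2 \} \ne 0$, then
$\lambda_0 \lambda_2 \in \mathfrak{g}$. By induction along chains, $\mathfrak{g}$ contains
every quadratic form.

Now we argue as in \cite{Kr74}. Among all finite lists of these vectors and all $k$, choose
those that maximise the rank of \eqref{eq:block}. Locally the image is a submanifold. The
right-invariant vector field of each shear is tangent to it, since otherwise one more factor
would raise the rank. Their brackets are then tangent to it too, so the rank is full.

\step{3}{Realise the list by encounters.}
Keep the normals of this list fixed. Some maximal minor of the derivative of \eqref{eq:block}
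is a non-zero polynomial in $k$ and the times, so we can take
$0 < t_1 < \cdots < t_\ell < \tau$. It remains to approximate any given time $t_0$ and normal
$\pi_l^* e_0$ by those of an encounter.

Let $b(e)$ be the point of $\partial B_l$ with outward normal $e$. If the line
$\pi_l(q+tv)$ misses $B_l + a$, its closest approach is determined by
\begin{equation}
a = \pi_l (q + t v) - b(e) - r e, \qquad e \perp \pi_l v, \qquad r > 0 .
\label{eq:far}
\end{equation}
The numbers $\ip{a}{\pi_l v}$, for $a \in \pi_l \Lambda$, are dense in $\R$. Take a lattice
point nearest to $-R e_0$. Its product with $\pi_l v$ is bounded as $R \to \infty$. By adding
one of finitely many lattice vectors, we bring this product within any given tolerance of
$\ip{\pi_l (q + t_0 v) - b(e_0)}{\pi_l v}$. For the resulting $a$ and large $R$, the line
misses $B_l + a$. By \eqref{eq:far}, $t$ stays bounded and $e \to e_0$ as $R \to \infty$, and
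therefore $t$ is as close to $t_0$ as we wish.
\end{proof}

\subsection{Periodic orbits with isolated encounters}
\label{sub:closing}

We use two standard consequences of Assumption \ref{as:hyp}. They are the stable manifold and
absolute continuity theorems for maps with singularities \cite{KaSt86,SiCh87}, and Katok's
closing lemma \cite{Ka80}. Appendix \ref{app} recalls why they apply.
\begin{enumerate}
\item[(P1)] Almost every $y \in \cM$ has an $n$-dimensional local stable manifold $W^s(y)$.
The forward orbits of its points are regular, hit the same scatterers as the orbit of $y$, and
approach it exponentially. Its tangent vectors are contracted to zero. A measurable set is
$\mu$-null if, for almost every $y$, it meets $W^s(y)$ in a set of zero $n$-dimensional volume.
\item[(P2)] Up to a null set, $\cM$ is a countable union of compact sets $\cB$, each with a
constant $\chi > 0$ and the following property. For every $\delta > 0$, if $y$ and $f^b y$
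belong to $\cB$ and are sufficiently close, independently of $b \ge 1$, then there is a
regular hyperbolic periodic point $z = f^b z$ that hits the same scatterers and satisfies
${\rm dist}(f^j z, f^j y) \le \delta e^{-\chi \min(j,b-j)}$ for $0 \le j \le b$.
\end{enumerate}

A potential cannot distinguish two encounters with the same gap. So we must close an orbit
without creating any such coincidence.

\begin{proposition}
For almost every $x \in \cM$ the following holds. Given finitely many encounters on the
forward orbit of $x$, there are regular hyperbolic periodic points, arbitrarily close to $x$
and of arbitrarily large period, for which these encounters persist and are isolated.
\label{pr:closing}
\end{proposition}

\begin{proof}
The {\em marked values} of a flight are the initial value and the minimum value of each gap
function on it. They are uniformly Lipschitz functions of the end points of the flight. Gap
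functions are convex along a flight. So an encounter on a periodic orbit is isolated if its gap
differs from every other marked value in one period.

\step{1}{Exclude exact coincidences.}
Let $g$ be the gap of an encounter at time $t_0$. For almost every orbit, any other marked
value $\tilde{g}$ is either the value of a gap function at an impact or the gap of another
encounter. In both cases $d\tilde{g}$ vanishes on variations with $\delta q(t_1) = 0$, where
$t_1$ is the relevant time.

If $t_1 \ne t_0$, then by \eqref{eq:noconj} the map to $\delta q(t_0)$ is an isomorphism on
this $n$-dimensional space of variations. So $dg \ne d\tilde{g}$ by \eqref{eq:dg}. If
$t_1 = t_0$ and $g = \tilde{g}$, then again $dg \ne d\tilde{g}$, because in cases (S) and (H)
distinct gap functions cannot have the same positive value and the same gradient at a point.
Thus the coincidences lie in countably many hypersurfaces, and almost every orbit has none.

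\step{2}{Show near coincidences are rare.}
Let $\Delta(y,r)$ be the minimum of $1$ and the distance from $r$ to the marked values of the
flight starting at $y$. If this flight has length $\tau(y)$, it has at most
$C_R (1 + \tau(y))$ marked values below $R+1$. The mean free path is finite, so
$\Delta^{-1/2}$ is integrable on $\cM \times (0,R)$ for each $R$.

Let $G(y)$ be the set of $r > 0$ such that, for some $j_0$,
\[
\sum_{j=j_0}^b \Delta(f^j y, r)^{-1/2} = O(b) \qquad \text{as } b \to \infty .
\]
By the theorems of Birkhoff and Fubini, $G(y)$ has full measure for almost every $y$. If
$r \in G(y)$, then $\Delta(f^j y,r) \ge c j^{-2}$ for large $j$. For $x \in W^s(y)$,
exponential convergence then gives $\Delta(f^j x,r) \ge \frac{1}{2} \Delta(f^j y,r)$ for large
$j$. Hence $G(y) \subset G(x)$.

Let $g$ be the gap of an encounter on the initial flight. By \eqref{eq:noconj}, no non-zero
tangent vector of $W^s(y)$ has $\delta q(t_0) = 0$. So $\delta q(t_0)$ takes all values on
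each tangent space, and $g$ has no critical points on $W^s(y)$. Thus
$g(x) \in G(y) \subset G(x)$ for almost every $x \in W^s(y)$ in the domain of $g$. By (P1),
$g(x) \in G(x)$ almost everywhere. By invariance of $\mu$ this holds for encounters on every
flight, and by reversibility it holds for the backward orbit too.

Now fix a typical $x$ and finitely many encounters. Let $\Delta_j$ be the minimum of $1$ and
the distances between their gaps and the marked values of the flight starting at $f^j x$. We
omit the comparison of an encounter with itself. By Step 1 and the above, there is a constant
$C$ such that
\begin{equation}
\sum_{|j| \le 2b} \Delta_j^{-1/2} \le C b \qquad \text{for all } b \ge 1 .
\label{eq:cesaro}
\end{equation}

\step{3}{Close the orbit at good times.}
We may assume the orbit of $x$ visits one of the sets $\cB$ with frequency $\vartheta > 0$.
Fix in advance a sequence of finite partitions of $\cB$ with mesh tending to zero. We may also
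assume every cell has equal forward and backward frequencies.

Let $D = 6C/\vartheta$. For a given $b$, call an integer $i$ {\em good} if
\[
\Delta_j^{-1/2} \le D (1 + |i-j|)^2 \qquad \text{for all } |j| \le 2b .
\]
Since $\sum_{i \in \Z} (1+|i|)^{-2} < 3$, by \eqref{eq:cesaro} at most
$3Cb/D = \vartheta b/2$ integers are not good. A cell of frequency $\vartheta'$ is visited
$\vartheta' b + o(b)$ times in each of $[-2b,-b)$ and $(b,2b]$. So for each partition and all
large $b$, some cell is visited at good times $i_- \in [-2b,-b)$ and $i_+ \in (b,2b]$.
Otherwise at least $\vartheta b - o(b)$ integers would fail to be good.

Given $\delta > 0$, take a fine enough partition and apply (P2) between $i_-$ and $i_+$. Let
$d_j = \min(j - i_-, i_+ - j) \le 2b$. Closing the orbit changes the marked values of flight
$j$ by $O \big( \delta e^{-\chi d_j} \big)$, and the selected gaps by
$O \big( \delta e^{-\chi b} \big)$. Since $i_\pm$ are good,
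\[
\Delta_j \ge D^{-2} (1 + d_j)^{-4} \ge D^{-2} (1 + 2b)^{-4} .
\]
For small $\delta$, uniformly in $j$ and $b$, both changes are less than $\Delta_j/3$. So no
coincidence is created. Finally, $\delta$ is arbitrarily small and $b$ is arbitrarily large.
\end{proof}

\section{Calculations for the soft system}
\label{sec:soft}

\subsection{The rescaled return map}

Let $\gamma(t) = (q(t),p(t))$ be a periodic orbit of a soft system. Suppose it has isolated
encounters $(\rho_j,t_j)$, with $0 < t_1 < \cdots < t_J$ in one period, and corresponding
quantities $r_j$, $\kappa_j$, and $\nu_j$. Suppose no gap function takes any of the values
$r_j$ at $q(0)$.

Let $\Pi$ be a transversal section through $\gamma(0)$ in the energy surface, with symplectic
coordinates centred at $\gamma(0)$. Let $M$ be the derivative of the return map, and let
$\xi_j$ be the vectors of the encounters. We call $(M,\xi_1,\ldots,\xi_J)$ the {\em data} of
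these encounters.

Given $\beta_j \in C_c^\infty(\R)$ and small $h > 0$, we add to the potential the function
\begin{equation}
w_h(r) = h^{3/2} \sum_{j=1}^J \beta_j \left( \frac{r - r_j}{h} \right).
\label{eq:wh}
\end{equation}
This leaves $\Pi$ unchanged. Let $P_h$ be the new return map, and $g_{i,h}$ be the new gap of
the $i^{\rm th}$ encounter. Define
\begin{equation}
\hat{\beta}_j(u) = \frac{1}{\kappa_j} \int_{-\infty}^\infty
\beta_j \left( u + \frac{y^2}{2 \kappa_j} \right) dy, \qquad
S_j(Z) = Z + \hat{\beta}_j' \big( \omega(\xi_j,Z) \big) \, \xi_j .
\end{equation}

\begin{lemma}
As $h \to 0$,
\begin{align}
h^{-1} P_h(hZ) &\to M \circ S_J \circ \cdots \circ S_1 (Z), \label{eq:limP} \\
h^{-1} \big( g_{i,h}(hZ) - r_i \big) &\to
\omega \big( \xi_i, S_{i-1} \circ \cdots \circ S_1 (Z) \big), \quad \text{if } \beta_i = 0 .
\label{eq:limg}
\end{align}
The convergence holds with all derivatives on compact sets. If the $\beta_j$ depend linearly
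on finitely many parameters, this includes derivatives with respect to the parameters.
Moreover, the first four derivatives of $\hat{\beta}_j$ at $0$ can be prescribed arbitrarily.
\label{le:rescale}
\end{lemma}

\begin{proof}
Write a perturbed orbit as $\gamma(t) + h Z(t)$, where $Z = (Z_q,Z_p)$. While $Z$ stays in a
fixed ball,
\begin{equation}
\begin{split}
\dot{Z} &= A(t) Z + O(h) \\
&\quad - h^{-1/2} \sum_{j,\rho}
\beta_j' \left( \frac{\rho(q(t)) - r_j}{h} + \ip{\nabla \rho}{Z_q} + O(h) \right)
\big( (0,\nabla \rho) + O(h) \big),
\end{split}
\label{eq:Z}
\end{equation}
where $A(t)$ is the linearisation along $\gamma$, and gradients are evaluated at $q(t)$. All
error estimates in this proof remain valid after differentiation with respect to the state and
the parameters.

Each summand contributes $O(h^{-1/2})$ to \eqref{eq:Z}, and vanishes unless
$\rho(q(t)) - r_j = O(h)$. Since the encounters are isolated, this confines $t$ to finitely
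many intervals of length $O(h)$ and, for $\rho = \rho_j$, to one window
$t - t_j = O(h^{1/2})$. The time integral of the contribution over the short intervals is
$O(h^{1/2})$.

In the window we take as independent variable $y = \kappa_j (t - t_j) h^{-1/2}$, which to
leading order is the scaled normal velocity. Apart from the terms just estimated,
\eqref{eq:Z} becomes the regular equation
\[
\frac{dZ}{dy} = -\frac{1}{\kappa_j} \,
\beta_j' \left( \frac{y^2}{2 \kappa_j} + \ip{\nu_j}{Z_q} \right) (0,\nu_j) + O(h^{1/2})
\]
on a bounded interval. In the limit $Z_q$ is constant, so $Z$ jumps by
$\hat{\beta}_j'(\ip{\nu_j}{Z_q}) \, (0,-\nu_j)$. Choose the ball to contain the limiting
solutions in its interior, and apply Gronwall's inequality to the equation and its variational
equations. Then, away from the times $t_j$ with $\beta_j \ne 0$, the function $Z(t)$ converges
to the linearised flow with these jumps. So do all its derivatives with respect to $Z(0)$ and
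the parameters. Carried back to $\Pi$, the $j^{\rm th}$ jump is $S_j$, by \eqref{eq:dg}.

Both $P_h$ and $g_{i,h}$ are read off where the orbit crosses a transversal hypersurface near
some $\gamma(t_*)$. For $g_{i,h}$ the hypersurface is $\ip{\nabla \rho_i}{p} = 0$. Put
$t = t_* + h \theta$ and write the state as $\gamma(t_*) + hY$. Then
$\frac{dY}{d\theta} = \dot{\gamma}(t_*) + O(h^{1/2})$. By the implicit function theorem, the
value of $Y$ at the crossing converges with all derivatives to the projection of
$\lim Z(t_*)$ along $\dot{\gamma}(t_*)$. This gives \eqref{eq:limP} and \eqref{eq:limg}.

Finally, if $\beta_j$ is supported in $(1,2)$, integration by parts gives
\[
\hat{\beta}_j^{(i)}(0) = \sqrt{\frac{2}{\kappa_j}} \int_1^2 \beta_j^{(i)}(u) \, u^{-1/2} \, du
= C_i \int_1^2 \beta_j(u) \, u^{-i-1/2} \, du,
\]
with $C_i \ne 0$. These functionals of $\beta_j$ are linearly independent.
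\end{proof}

\subsection{Velocity jumps as unknowns}

If $\hat{\beta}_j'(0) = 0$ and $\hat{\beta}_j''(0) = k_j$ for all $j$, then the limit
\eqref{eq:limP} fixes the origin and has derivative
\begin{equation}
L = M \, T_{\xi_J}(k_J) \cdots T_{\xi_1}(k_1).
\label{eq:L}
\end{equation}
We need real $k_j$ that make $L$ elliptic, however strongly hyperbolic $M$ may be. The
equations for the $k_j$ are nonlinear, so instead we solve for the velocity jumps received by
one solution.

\begin{lemma}
Let $J = 2^{n+2} - 2n - 4$. There is a polynomial $\cP$, not identically zero on
$\Sp \times (\R^{2n})^J$, with the following property. If
$\cP(M,\xi_1,\ldots,\xi_J) \ne 0$, then for some $k \in \R^J$ the matrix $L$ is elliptic and
non-resonant, and $\xi_1$ has a non-zero component in each of its $n$ invariant planes.
\label{le:place}
\end{lemma}

\begin{proof}
We first show, by induction on $n$, that $L$ can be made elliptic for a dense set of data. The
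case $n = 0$ is vacuous. Let $J'$ be the value of $J$ for $n-1$, so $J = 2J' + 2n$. We start
from arbitrary data and allow finitely many arbitrarily small changes to it.

\step{1}{Create a fixed vector.}
Fix $Z_0 \ne 0$ and put $Z_j = Z_{j-1} + c_j \xi_j$, with unknown jumps $c_j$. We require
\begin{equation}
c_{2i} = 0 \ \text{ and } \ \omega(\xi_{2i}, Z_{2i-1}) = 0 \quad (1 \le i \le J'),
\qquad Z_J = M^{-1} Z_0 .
\label{eq:linear}
\end{equation}
We may assume $\omega(\xi_{2i},\xi_{2i-1}) \ne 0$ for $i \le J'$, and that the last $2n$
vectors form a basis. Then the linear equations \eqref{eq:linear} determine
$c_1,c_3,\ldots,c_{2J'-1}$ successively, and after these the last $2n$ jumps.

Call the indices $2,4,\ldots,2J'$ {\em free}. For all other $j$, put
\begin{equation}
k_j = \frac{c_j}{\omega(\xi_j, Z_{j-1})},
\label{eq:k}
\end{equation}
so that $T_{\xi_j}(k_j) Z_{j-1} = Z_j$. We can make the denominators non-zero as follows. For
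odd $j < 2J'$, the vector $Z_{j-1}$ is a symplectic image of $Z_0$ and does not depend on
$\xi_j$, so it suffices to perturb $\xi_j$. For $j > 2J'$, we first arrange that
$\omega(\xi_j,Z_{2J'}) \ne 0$. The denominators are then non-zero affine functions of the
target $M^{-1} Z_0$, so it suffices to perturb $M$.

By \eqref{eq:linear}, the free shears do not alter this solution. Hence $L Z_0 = Z_0$ for all
values of the free parameters.

\step{2}{Reduce the dimension.}
Freeze the numbers \eqref{eq:k}. Let $A_j$ be the product of the first $j$ shears with the
free parameters set to zero. Then
\[
L = M' \, T_{\xi'_{J'}}(k_{2J'}) \cdots T_{\xi'_1}(k_2), \qquad
M' = M A_J, \qquad \xi'_i = A_{2i}^{-1} \xi_{2i} .
\]
Here $M'$ fixes $Z_0$, and each $\xi_i'$ lies in $W = \{ Z \mid \omega(Z,Z_0) = 0 \}$. So
these objects induce data on the symplectic space $W/\R Z_0$ of dimension $2n-2$.

The frozen matrices $A_j$ do not involve $M$ or the $\xi_{2i}$ with $i \le J'$. Also the
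stabiliser of $Z_0$ maps openly onto the symplectic group of $W/\R Z_0$. Thus every small
change of the induced data comes from a small change of $M$ and these $\xi_{2i}$ that keeps
$M' Z_0 = Z_0$ and $\xi_i' \in W$. By the induction hypothesis, we can make the map induced by
$L$ elliptic. Then $L$ is the symplectic direct sum of an elliptic matrix and a unipotent
$2 \times 2$ matrix. The latter is a limit of elliptic matrices, so a last small change of $M$
makes $L$ elliptic. This completes the induction.

\step{3}{Obtain the polynomial.}
With $k$ and the $\xi_j$ fixed, changing $M$ moves $L$ freely in $\Sp$. So we can also achieve
non-resonance and the condition on $\xi_1$. The set of data for which the conclusion holds is
therefore dense, and it is semi-algebraic by the Tarski--Seidenberg theorem. Its complement
has lower dimension, so lies in the zero set of a polynomial of the required kind.
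\end{proof}

\subsection{Main arguments}

\begin{proof}[Proof of Theorem \ref{th:main}]
In Steps 1 and 2 we construct a hyperbolic periodic orbit. In Step 3 we put its data in
general position, and in Step 4 we stabilise it. Let $J$ and $\cP$ be as in
Lemma \ref{le:place}.

\step{1}{Choose a billiard orbit.}
Call an encounter {\em close} if its gap is less than $\eta$. Near a point of $\partial Q$
where only one gap function vanishes, take an interior point and a velocity $v$ tangent to the
level set with $\pi_l v \ne 0$. This gives a close encounter, so a set of flights of positive
measure contain one. By Poincar\'e recurrence, there is a point $x$ whose forward orbit has
infinitely many such flights, which satisfies Proposition \ref{pr:closing}, and all of whose
flights contain blocks.

Select $J$ close encounters and $J+1$ blocks, all on different flights, so that they alternate
in time, starting and ending with a block. Proposition \ref{pr:closing} gives a regular
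hyperbolic periodic orbit on which all the selected encounters are isolated. If it starts
close enough to $x$, the blocks remain blocks and the close encounters remain close. If the
billiard is ergodic, we also take the orbit of $x$ to be dense, so the periodic orbit can be
made $\eta$-dense. Let $K \subset (0,\infty)$ be a compact neighbourhood of the selected gaps.

\step{2}{Soften the impacts.}
Place $\Pi$ just before the first block, at a point where no gap function equals a selected
gap. By Lemma \ref{le:wall} and the implicit function theorem, for small $\ee$ the periodic
orbit continues to a hyperbolic periodic orbit of $U_\ee$ with energy $\frac{1}{2}$. The
selected encounters and their data converge as $\ee \to 0$. These encounters remain isolated:
near the impacts all gap functions stay away from the selected gaps, and elsewhere the orbits
converge in $C^2$. So for all $\ee$ less than some $\ee_0$, the soft orbit has every property
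listed in Step 1. Fix such an $\ee$.

\step{3}{Put the close encounters in general position.}
Apply \eqref{eq:wh} to all the selected encounters, with $\beta_j = 0$ at the $J$ close ones.
At each encounter in a block use $k_j \beta_j$, where $\hat{\beta}_j'(0) = 0$,
$\hat{\beta}_j''(0) = 1$, and $k_j$ is a parameter. The limit \eqref{eq:limP} fixes the origin
for all $k$, and is hyperbolic there for $k = 0$. So for small $h$, and $k$ in a fixed
neighbourhood of $0$, the rescaled return map has a fixed point that tends to $0$ with all
$k$-derivatives as $h \to 0$.

Let $\Psi_h(k)$ be the data of the $J$ close encounters on the corresponding periodic orbit.
By Lemma \ref{le:rescale}, $\Psi_h$ converges with all derivatives to
\[
\Psi_0(k) = \left( M G_J \cdots G_0, \ G_0^{-1} \xi_1, \ (G_1 G_0)^{-1} \xi_2, \ \ldots, \
(G_{J-1} \cdots G_0)^{-1} \xi_J \right).
\]
Here $(M,\xi_1,\ldots,\xi_J)$ is the unperturbed data, and $G_i$ is the product
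\eqref{eq:block} for the $i^{\rm th}$ block.

The map $\Psi_0$ is polynomial, so is defined for all $k$. The $G_i$ vary independently over
sets with non-empty interior in $\Sp$. Each $\xi_i$ is non-zero, and $\Sp$ acts transitively on
non-zero vectors. So the image of $\Psi_0$ has non-empty interior in the connected analytic
manifold $\Sp \times (\R^{2n})^J$. Hence $\cP \circ \Psi_0$ is a non-zero polynomial, and one
of its Taylor coefficients at $k = 0$ is non-zero. The same is true of $\cP \circ \Psi_h$ for
some small $h$, which we now fix. Therefore $\cP(\Psi_h(k)) \ne 0$ for arbitrarily small $k$.

Since $h$ is fixed, the resulting correction to the potential is as small as we wish in
$C^\infty$. In particular, the close encounters remain close and isolated.

\step{4}{Stabilise the orbit.}
Take the potential and orbit from Step 3, and let $k_1,\ldots,k_J$ and $L$ be given by
Lemma \ref{le:place}. Apply \eqref{eq:wh} again, now to the close encounters only and with a
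new value of $h$. Choose the $\beta_j$ so that
\[
\hat{\beta}_1'(u) = k_1 u + 4 u^3 + O(u^4), \qquad
\hat{\beta}_j'(u) = k_j u + O(u^4) \quad (j \ge 2).
\]
Let $\lambda = \omega(\xi_1,\cdot)$. Since $\lambda(\xi_1) = 0$, the limit \eqref{eq:limP}
equals $L \circ \Phi + O(|Z|^4)$, where $\Phi(Z) = Z + 4 \lambda(Z)^3 \xi_1$ is the time-one
map of $\lambda^4$. There are no quadratic terms, so the form in its Birkhoff normal form is
the average of $\lambda^4$ over the invariant tori of $L$.

In suitable action-angle coordinates for $L$, we have
$\lambda = \sum_a b_a \sqrt{2 I_a} \cos \varphi_a$. Every $b_a$ is non-zero, by the condition
on $\xi_1$. With $x_a = b_a^2 I_a$, the average of $\lambda^4$ is
\[
\frac{3}{2} \sum_a x_a^2 + 6 \sum_{a<a'} x_a x_{a'}
= 3 \Big( \sum_a x_a \Big)^2 - \frac{3}{2} \sum_a x_a^2 .
\]
The Hessian of this form has eigenvalues $6n-3$, once, and $-3$, with multiplicity $n-1$. So
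the origin is a KAM-stable fixed point of the limit map. By Lemma \ref{le:rescale}, for small
$h$ the soft system has a KAM-stable periodic orbit within $O(h)$ of the previous orbit.

This second correction is supported in $K \cap (0,\eta)$ and is $O(h^{1/2})$ in $C^1$. So the
sum $w$ of the two corrections can be made to satisfy \eqref{eq:small}. It can also be made to
satisfy $U_\ee' + w' < 0$, because $U_\ee'$ is bounded away from zero on $K$. Finally,
$\eta$-density is an open property, so is preserved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:soft}]
Take any softening, and apply Theorem \ref{th:main} with $\eta = \frac{1}{j}$ to obtain a set
$K_j$. Choose $\ee_j \downarrow 0$ so that for $\ee \le \ee_j$ the theorem applies and
$U_\ee < \frac{1}{j}$ on $K_j$. For $\ee_{j+1} < \ee \le \ee_j$, let $w_\ee$ be given by the
theorem with $s = j$ and $\delta = \frac{1}{j}$. The inverses of $U_\ee + w_\ee$ and $U_\ee$
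agree on $\big[ \frac{1}{j}, 1 \big]$, so $U_\ee + w_\ee$ is a softening.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:generic}]
The set $\cU$ is a $G_\delta$ subset of the Fr\'echet space defined by \eqref{eq:norms}, so is
a Baire space. Let $\cU_j$ consist of the potentials with a KAM-stable periodic orbit of energy
greater than $j$. In the ergodic case we also require the orbit to be $\frac{1}{j}$-dense.
These properties are open in the potential and in the energy, so it suffices to show that
$\cU_j$ is dense.

Let $U \in \cU$, $s \ge 0$, and $0 < \eta < \frac{1}{j}$. Modify $U$ on $(0,\eta)$, keeping
$U' < 0$, so that $U(r) = \frac{1}{r}$ near $0$. This change has zero seminorm
$\| \cdot \|_{s,\eta}$, and makes $\ee U$ a softening. For small $\ee < \frac{1}{2j}$,
Theorem \ref{th:main} provides $w$ with $\| w/\ee \|_{s,\eta}$ arbitrarily small. After a
rescaling of time, the system $\ee U + w$ at energy $\frac{1}{2}$ is the system $U + w/\ee$ at
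energy $\frac{1}{2 \ee}$. Hence $U + w/\ee \in \cU_j$.
\end{proof}

\section{Discussion}
\label{sec:conc}

We have shown that no Sinai billiard, and no hyperbolic hard-ball gas, is stably ergodic under
softening. One encounter acts in only one direction. However, a typical orbit has infinitely
many encounters, and a number of them depending only on $n$ is enough to remove every unstable
direction. So neither high dimension nor strong hyperbolicity prevents stable motion.

The results concern suitably corrected potentials and generic potentials. They do not decide
whether a prescribed potential, such as an exact inverse power, gives an ergodic gas. The
correction has a uniformly small force, but its second derivative is large at gaps below
$\eta$. The topology in Theorem \ref{th:generic} permits this, since each of its seminorms
ignores a neighbourhood of the core. We obtain no useful lower bound on the measure of the
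tori, so the results are compatible with a chaotic component of nearly full measure.

Two restricted versions of the problem are not covered. First, Lemma \ref{le:place} uses
shears of both signs, and the corrected potentials need not be convex. Second,
Lemma \ref{le:block} uses encounters with distant periodic images. The correction at those
distances is arbitrarily small in $C^\infty$, but potentials of strictly short range would need
a different argument for general position.

\appendix

\section{Estimates for regular impacts}
\label{app}

\begin{proof}[Proof of Lemma \ref{le:wall}]
Away from $\partial Q$ the potential tends to zero with all derivatives, so it suffices to
treat one impact. Let $\rho$ be the gap function that vanishes there. Its gradient has constant
length $c$. In local coordinates $(\rho,z)$, with $z$ constant along gradient lines,
\[
H = \tfrac{1}{2} c^2 p_\rho^2 + F_\ee(\rho,z,p_z) + U_\ee(\rho),
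\]
where $F_\ee$ converges with all derivatives to the tangential kinetic energy. Fix $u_0 > 0$
less than half the normal kinetic energy at the impact.

Where $U_\ee(\rho) \le u_0$, we use $\rho$ as the independent variable and eliminate $p_\rho$
through $H = \frac{1}{2}$. Near the impact $p_\rho$ stays away from zero in this region. The
equations for $(z,p_z,t)$ involve $U_\ee$ only through its value, which is bounded and tends to
zero for each $\rho > 0$. Derivatives with respect to the initial point do not act on $U_\ee$.
Also $U_\ee^{-1}(u_0) \to 0$. So by Gronwall's inequality, this passage converges with all
derivatives to free flight up to $\rho = 0$.

Where $u = U_\ee(\rho) \ge u_0$, we use $u$ in place of $\rho$, and rescale time by
$dt = -(U_\ee^{-1})'(u) \, d\theta$. The equations converge with all derivatives to
\[
\frac{du}{d\theta} = -c^2 p_\rho, \qquad \frac{dp_\rho}{d\theta} = 1, \qquad
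\frac{dz}{d\theta} = 0, \qquad \frac{dp_z}{d\theta} = 0, \qquad \frac{dt}{d\theta} = 0 .
\]
Solutions of this system return transversally to $u = u_0$ with $p_\rho$ reversed. This is the
elastic reflection.
\end{proof}

Finally we recall why (P1) and (P2) apply. For $x \in \cM$, let $\varrho(x)$ be the least of
the following: $1$, the reciprocal of the flight time, the normal speeds at the two ends of the
flight, and the non-zero marked values of the flight. By the implicit function theorem, there
is a constant $C$ such that, for almost every $x$, the map $f$ is a diffeomorphism on the ball
of radius $\varrho(x)^C/C$ about $x$. On this ball $Df$, $(Df)^{-1}$, and $D^2 f$ are bounded
by $C \varrho(x)^{-C}$.

The measure of $\{ \varrho < u \}$ is bounded by a constant times a positive power of $u$.
Indeed, long flights have measure $O(u)$ because the mean free path is finite. Small normal
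speeds have measure $O(u^2)$. The flux of Liouville measure through encounters with gap below
$u$ is $O(u)$. A second small gap at an impact occurs only in case (H), where it is a sublevel
condition on one of finitely many non-zero analytic functions. Thus $\log \varrho$ is
integrable, and $\varrho(f^j x)$ decays subexponentially almost everywhere. These are the
estimates on which the theory of \cite{KaSt86} rests.

In particular, we have Lyapunov charts whose sizes vary at an arbitrarily small exponential
rate. The sets $\cB$ are compact sets on which the charts are continuous and the exponents
exceed $3 \chi$ in modulus. The exponential estimate in (P2) comes from the usual proof of the
closing lemma. Use the charts along the orbit of $y$, but replace the chart at $f^b y$ by the
chart at $y$. In these charts each step is a hyperbolic linear map, with contraction and
expansion rates of at least $2 \chi$, plus a term with small Lipschitz constant. This term
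vanishes at the origin except in the last step, where its size is proportional to
${\rm dist}(y,f^b y)$. The contraction mapping theorem, applied to periodic sequences with the
norm $\max_j |z_j| e^{\chi \min(j,b-j)}$, gives a hyperbolic periodic orbit of comparably small
norm. This orbit lies inside the charts, so is regular.

\end{document}
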